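\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Real}{Re}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dg}{^\circ}

\begin{document}

\title{Bloch's constant is greater than $0.46$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Bloch's constant satisfies $B>0.46$. The best previous lower bound, due to Wikstr\"om, was $0.4483\ldots$, and it is known that $B<0.4719$. The proof corrects Ahlfors' metric by potentials attached to the Delaunay triangles of the branch points. Its numerical part consists of a few inequalities in one variable and a short table.
\end{abstract}

\maketitle

\section{Introduction}

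If $F$ is holomorphic and non-constant on the unit disc $\D$, write $\beta(F)$ for the supremum of the radii of the discs on which $F^{-1}$ has a holomorphic branch. Bloch's constant is $B=\inf\{\beta(F):F'(0)=1\}$. The bounds
\[
 0.4330\ldots=\frac{\sqrt3}{4}\le B\le
 \frac{\Gamma(1/3)\Gamma(11/12)}{\Gamma(1/4)\sqrt{1+\sqrt3}}=0.47186\ldots
\]
are due to Ahlfors~\cite{Ahlfors} and to Ahlfors and Grunsky~\cite{AG}. Heins~\cite{Heins} showed that the first inequality is strict. Bonk~\cite{Bonk}, Chen and Gauthier~\cite{CG} and Xiong~\cite{Xiong} raised the lower bound by $10^{-14}$, $2\cdot10^{-4}$ and $3\cdot10^{-4}$, respectively. Recently Wikstr\"om~\cite{W} combined Bonk's method with linear programming and a large computation in interval arithmetic, and obtained
\[
 B\ge\sqrt3/4+0.0153=0.4483\ldots .
\]
The upper bound was long conjectured to be sharp, but Zhang~\cite{Zhang} has now lowered it by $1.3\cdot10^{-9}$.

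We prove the following.

\begin{theorem}\label{thm:main}
$B>0.46$.
\end{theorem}

This shortens the interval known to contain $B$ from $0.0235$ to $0.0119$. The theorem follows by scaling from the next statement.

\begin{proposition}\label{prop:main}
If $\beta(F)\le R_0:=\sqrt{75/352}=0.461593\ldots$, then $|F'(0)|\le e^{0.00344}$.
\end{proposition}

We use neither Bonk's distortion theorem nor the computations of~\cite{W}, and return instead to the method of Ahlfors. His metric on the Riemann surface of $F^{-1}$ depends only on the distance $\rho$ to the nearest branch point. It has curvature $-4$, and its density decreases until $\rho=\sqrt3/4$. Continuing the density by a constant creates \emph{holes} $\{\rho>\sqrt3/4\}$ in which the curvature vanishes. On the other hand, the metric carries extra negative curvature along the \emph{ridges}, where the nearest branch point changes. Ahlfors' argument discards this surplus, and we move it into the holes.

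To do so we cover the surface by triangles with vertices at branch points and circumradius at most $\beta(F)$. Such coverings were used for the spherical Bloch problem by Bonk and Eremenko~\cite{BE}, who redistributed curvature by a bi-Lipschitz change of metric. Our change is conformal. Each triangle contributes a potential, supported in its circumscribed disc, that pays for its part of the holes with its own share of the ridges.

Section~\ref{sec:surface} describes the ridges and the triangles. Section~\ref{sec:pot} constructs the potentials and reduces their positivity to an inequality for plane triangles, which is proved in Section~\ref{sec:tri}. The potentials are assembled in Section~\ref{sec:proof}. Section~\ref{sec:num} explains how to reproduce the numerical values, and Section~\ref{sec:limits} discusses what remains open.

\subsection*{Constants}
Throughout,
\[
 \rho_0=\frac{\sqrt3}{4},\qquad r=\frac{\rho_0}{R_0}=\sqrt{0.88},\qquad
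 A_0=\arcsin r=69.73\ldots\dg,
\]
\[
 \gamma=\frac{10}{7},\qquad \kappa=4\gamma(\gamma-1)=\frac{120}{49}.
\]
Angles are in radians unless a degree sign is shown.

\section{Empty discs, ridges and triangles}\label{sec:surface}

Fix a non-constant $F$ with $\beta(F)\le R_0$, and a number $\sigma_1\in(0,1)$. We give $\D$ the flat metric $|F'(z)|\,|dz|$. Lengths, the area element $dA$ and the Laplacian $\Delta$ refer to the local coordinate $w=F(z)$. Differential inequalities are meant in the sense of distributions.

A \emph{disc} is a domain $D\subset\D$ that $F$ maps bijectively onto a Euclidean disc, with which we identify it. Its radius is at most $R_0$. Given $E\subset\D$, we call $D$ \emph{empty} if it misses $E$. The points of $E$ on $\partial D$ are its \emph{contact points}.

\begin{lemma}\label{lem:E}
There is a set $E$, without accumulation points in $\D$, such that
\begin{enumerate}
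\item[(i)] $E$ contains all critical points of $F$, and no other point with $|z|\le\sigma_1$;
\item[(ii)] the empty discs that meet a given compact set all lie in one compact subset of $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\sigma_1<\sigma_2<\cdots\to1$. For $n\ge2$ let $\eta_n>0$ be the flat distance from the circle $|z|=\sigma_n$ to the union of its two neighbours. Suppose that a disc meets both neighbours. It then contains a segment that crosses $|z|=\sigma_n$ at a point $p$ at distance at least $\eta_n$ from both ends. By the intersecting chords theorem, $p$ has distance at least $\eta_n^2/(2R_0)$ from the boundary of the disc. It therefore suffices to add to the critical points a finite $\eta_n^2/(3R_0)$-net on each circle $|z|=\sigma_n$, $n\ge2$.
\end{proof}

Fix such a set $E$. An empty disc is relatively compact and has finitely many contact points. Analytic continuation of $F^{-1}$ gives two facts.
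\begin{enumerate}
\item[(a)] If two empty discs meet, then $F$ is injective on their union, and the contact points of either one project outside the other.
\item[(b)] If $D$ is empty, then every Euclidean disc that is close enough to $F(D)$, and contains the image of no contact point of $D$, lifts to an empty disc close to $D$.
\end{enumerate}

Let $\rho(p)\le R_0$ be the radius of the largest empty disc centred at $p$, with $\rho=0$ on $E$. By (b), $\rho$ is locally of the form $\min_V|w-V|$, where $V$ runs over finitely many contact points. The line segments along which two points $V,V'$ realise the minimum are the \emph{ridges}. Let $\mu$ be the measure on the ridges that has density $|V-V'|/\rho^2$ with respect to length. The normal derivative of $\rho$ jumps by $-|V-V'|/\rho$ across a ridge. Hence, if $Z$ is $C^1$ and piecewise smooth,
\begin{equation}\label{eq:lap}
 \Delta Z(\rho)=\frac{(\rho Z')'}{\rho}-\rho Z'(\rho)\,\mu
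 \qquad\text{on }\D\setminus E.
\end{equation}

Put $x=\rho/\rho_0$ and $H=\{x>1\}$. The logarithm of Ahlfors' density is
\[
 U=-\log\frac{\sqrt x\,(3-x)}{2}\quad(x\le1),\qquad U=0\quad(x\ge1).
\]
Thus $U\ge0$, and for $x\le 1$ we have $-\rho U'=\frac32\frac{1-x}{3-x}\ge\frac38(1-x^2)$. We shall use only the part
\[
 j(x)=\begin{cases}\frac25x,&0\le x\le\frac35,\\[2pt]
 \frac38(1-x^2),&\frac35\le x\le1,\\[2pt] 0,&x\ge1\end{cases}
\]
of this quantity. Since $j\le-\rho U'$, formula \eqref{eq:lap} gives
\begin{equation}\label{eq:U}
 \Delta U\ge4e^{2U}-4\cdot\one_H+j(x)\mu .
\end{equation}

For each empty disc with at least three contact points, fix a triangulation of their convex hull by diagonals. We call the resulting pieces \emph{triangles}, and write $D_T$ for the disc belonging to the triangle $T$. The following is a variant of \cite[Lemma 2.3]{BE}.

\begin{lemma}\label{lem:cover}
The triangles form a locally finite family that covers almost all of $\D$.
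\end{lemma}

\begin{proof}
Local finiteness follows from Lemma~\ref{lem:E}. Let $p\notin E$. Among the empty discs containing $p$, choose one, with centre $c$ and radius $R$, that maximises $R^2-|p-c|^2$. Suppose that $p$ is not in the convex hull of its contact points. Then some affine function $\lambda$ is positive at $p$ and negative at all of them. By (b), the disc $\{R^2-|w-c|^2+\varepsilon\lambda(w)>0\}$ is empty for small $\varepsilon>0$, which contradicts maximality. So $p$ lies in a triangle, or on one of countably many segments.
\end{proof}

Call a triangle \emph{active} if it meets $H$. A side is \emph{short} if the opposite angle is less than $A_0$; its length is then less than $2\rho_0$. The \emph{wedge} of a short side of $T$ is the open triangle spanned by that side and the centre of $D_T$.

\begin{lemma}\label{lem:wedge}
The wedges of the short sides of active triangles are pairwise disjoint.
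\end{lemma}

\begin{proof}
If a triangle lies in a Euclidean disc of radius $h$, each of its points is within distance $h$ of a vertex. Hence
\begin{equation}\label{eq:cap}
 \text{a chord cutting off a minor cap that contains an active triangle is longer than }2\rho_0 .
\end{equation}
Consider first two wedges in the same disc. By \eqref{eq:cap}, no active triangle lies in the minor cap of a short side. Since sides do not cross, the two wedges span disjoint arcs.

Now let the wedges belong to $T$ and $T'$, whose discs $D\ne D'$ meet and have centres $c,c'$. By (a) we may work in the plane, and the two circles cross at two points $P,P'$. Let $\Pi$ and $\Pi'$ be the closed half-planes, bounded by the line $PP'$, that contain $\partial D\setminus D'$ and $\partial D'\setminus D$. By (a), $T\subset\Pi$ and $T'\subset\Pi'$. If $c\in\Pi$ and $c'\in\Pi'$, the line separates the wedges.

Otherwise we may assume that $c\notin\Pi$. Then $c$ lies between $c'$ and the midpoint of $PP'$, and $|P-P'|>2\rho_0$ by \eqref{eq:cap}. The open minor arc $PP'$ of $\partial D'$ contains no contact point of $D'$, and its chord is longer than every short side. So it is disjoint from the arc spanned by the wedge of $T'$, and that wedge misses the convex cone with vertex $c'$ over the arc $PP'$. This cone contains $c$ and the minor cap $\overline D\cap\Pi$, and hence the wedge of $T$.
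\end{proof}

Define the decreasing function
\[
 \omega(u)=\frac{8\,j(\sqrt u/r)}{3u}
 =\begin{cases}\dfrac{16}{15r\sqrt u},&0<u\le0.3168,\\[8pt]
 \Bigl(\dfrac1u-\dfrac1{r^2}\Bigr)^{+},&u\ge0.3168 .\end{cases}
\]

\begin{lemma}\label{lem:ridge}
Let $D_T$ have centre $c$ and radius $R$, and let a short side of $T$ be opposite the angle $A$. Put $s=|w-c|/R$, and let $S$ be the part of its wedge where $s<\cos A$. For every continuous $\chi\ge0$,
\[
 \int_S\chi(s)\,j(x)\,d\mu\ge
 4R^2r^2\sin A\int_0^{\cos A}\omega(1-2s\cos A+s^2)\,\chi(s)\,ds .
\]
\end{lemma}

\begin{proof}
Let $V,V'$ be the ends of the side. For fixed $s$, the corresponding points of $S$ form a circular arc from the radius $cV$ to the radius $cV'$. At the two ends of this arc the nearest points of $E$ are $V$ and $V'$. For almost every $s$, the nearest point changes along the arc by finitely many jumps, which occur at ridges. The lengths of these jumps add up to at least $|V-V'|=2R\sin A$.

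On the arc we have $\rho\le R\sqrt u\le R_0\sqrt u$, where $u=1-2s\cos A+s^2$. As $j(x)/\rho^2$ decreases with $\rho$, it is at least $2r^2\omega(u)$ there. Finally, length along a ridge is at least $R\,|ds|$. Integration in $s$ gives the claim.
\end{proof}

\section{The potentials of a triangle}\label{sec:pot}

Let $D$ be a Euclidean disc with centre $c$ and radius $R$, and let $d$ be its hyperbolic distance of curvature $-1$. Put
\[
 q_D(w)=\frac{\kappa R^2}{(R^2-|w-c|^2)^2},\qquad L=-\Delta+q_D .
\]
The Green function of $L$ is $Q(d)/2\pi$, where $Q(d)=Q_{\gamma-1}(\cosh d)$ is a Legendre function of the second kind. By \cite[\S3.2]{Erdelyi},
\[
 Q(d)=Ce^{-\gamma d}G(e^{-2d}),\qquad
 G(z)={}_2F_1\bigl(\tfrac12,\gamma;\gamma+\tfrac12;z\bigr),\qquad
 C=\frac{\sqrt\pi\,\Gamma(\gamma)}{\Gamma(\gamma+\frac12)}>1.6159 .
\]
The series $G$ has positive coefficients, so $Q(d)\ge Ce^{-\gamma d}$.

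For the holes we replace $Q$ by the sum of a bounded kernel and a kernel of short range. Put $K_0=2.056$, $d_0=0.37$ and $M(d)=\frac{10}{17}K_0(1-e^{-17d/7})$, and define
\[
 K(d)=K_0e^{-\gamma d}\min\Bigl\{1,\frac{G(e^{-2d})}{G(e^{-2d_0})}\Bigr\},\qquad
 J(d)=\int_{\min(d,d_0)}^{d_0}\frac{1-M(t)}{\sinh t}\,dt .
\]
Since $1-M(d_0)=0.2830\ldots$, the kernel $J$ is non-negative and decreasing.

\begin{lemma}\label{lem:kernel}
For $\xi\in D$, regard $K$ and $J$ as functions of $d(\cdot,\xi)$. Then $LK\ge0$ and $LK-\Delta J\ge2\pi\delta_\xi$. Moreover, $\int_0^{d_0}J(d)\sinh d\;dd<0.01611$.
\end{lemma}

\begin{proof}
The measures $LK$ and $\Delta J+2\pi\delta_\xi$ are radial and vanish for $d>d_0$. For $d<d_0$, both give mass $2\pi M(d)$ to the hyperbolic disc of radius $d$ about $\xi$. On the circle $d=d_0$ the second has mass $2\pi(1-M(d_0))$, and the first has mass
\[
 2\pi K_0e^{-\gamma d_0}\sinh d_0\cdot\frac{2zG'(z)}{G(z)},\qquad z=e^{-0.74}.
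\]
The quotient $zG'/G$ can only decrease when the series is truncated, and the terms of degree at most $10$ give $2zG'/G>0.618$. So the first mass exceeds $2\pi\cdot0.2834$, which proves the two inequalities. The integral equals $\int_0^{d_0}(1-M(t))\tanh(t/2)\,dt$. This is less than $\frac12\int_0^{d_0}(1-M(t))\,t\,dt=0.016106\ldots$.
\end{proof}

Next we state the inequality that compares ridges with holes. Put
\[
 m(s)=(1-s)^2\bigl(1+0.9(s-\tfrac37)^2\bigr),\qquad
 \Lambda(k)=\int_0^k\omega(1-2ks+s^2)\,m(s)\,ds .
\]
Let $\ell(A)=0.572\sin A\,\Lambda(\cos A)$ for $A<A_0$, and $\ell(A)=0$ otherwise. Let $P_\theta(\xi)=(1-|\xi|^2)/|e^{i\theta}-\xi|^2$ be the Poisson kernel.

\begin{proposition}\label{prop:tri}
Let $T$ be a plane triangle inscribed in the unit circle, with angles $A_1\le A_2\le A_3$. Let $H(T)$ be the set of points of $T$ at distance greater than $r$ from all three vertices. Then, for every $\theta$,
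\[
 I:=\int_{H(T)}P_\theta^{\,\gamma}\,dA\le\ell(A_1)+\ell(A_2)+\ell(A_3).
\]
\end{proposition}

The proof is given in Section~\ref{sec:tri}. We now return to the surface. Let $T$ be an active triangle and $H_T$ a Borel subset of $T\cap H$. Let $\nu_T$ be the restriction of $j(x)\mu$ to the sets $S$ of Lemma~\ref{lem:ridge}, taken over all short sides of $T$. On $D_T$, with its own hyperbolic distance, define
\begin{align*}
 \varphi_T(w)&=\frac1{2\pi}\int Q(d(w,\eta))\,d\nu_T(\eta)
   -\frac2\pi\int_{H_T}K(d(w,\xi))\,dA(\xi),\\
 \psi_T(w)&=\frac2\pi\int_{H_T}J(d(w,\xi))\,dA(\xi).
\end{align*}
Both functions are continuous and tend to zero at $\partial D_T$. We extend them by zero. Finally, put $q(\rho)=\kappa(2\rho-\rho^2/R_0)^{-2}$.

\begin{lemma}\label{lem:phi}
We have $\varphi_T\ge0$, and on $\D\setminus E$,
\[
 \Delta\varphi_T\ge q\varphi_T-\nu_T,\qquad
 \Delta(\varphi_T-\psi_T)\ge q\varphi_T-\nu_T+4\cdot\one_{H_T}.
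\]
\end{lemma}

\begin{proof}
The logarithm of $(1-s)^{\gamma-2}(1+s)^{-\gamma}$ is stationary at $s=3/7$, and its second derivative exceeds $1.8$ on $[0,1)$. Evaluating at $3/7$ gives
\[
 \Bigl(\frac{1-s}{1+s}\Bigr)^\gamma\ge0.8271\,m(s).
\]
The left side equals $e^{-\gamma d(c,\eta)}$ when $s=|\eta-c|/R$. Use $d(w,\eta)\le d(w,c)+d(c,\eta)$, Lemma~\ref{lem:ridge}, and the inequality $0.8271\,Cr^2>0.572K_0$. This yields
\[
 \int Q(d(w,\eta))\,d\nu_T(\eta)\ge4K_0R^2e^{-\gamma d(w,c)}\sum_i\ell(A_i).
\]

Now rescale $D_T$ to the unit disc, and let $\theta=\arg w$. The difference $d(w,c)-d(w,\xi)$ increases as $w$ moves out along its radius, and tends to $\log P_\theta(\xi)$. Since $\rho_0/R\ge r$, the rescaled set $H_T$ lies in $H(T)$. Therefore
\[
 4\int_{H_T}K(d(w,\xi))\,dA(\xi)\le4K_0R^2e^{-\gamma d(w,c)}I,
\]
and Proposition~\ref{prop:tri} gives $\varphi_T\ge0$.

Inside $D_T$, the differential inequalities hold with $q_{D_T}$ in place of $q$, by Lemma~\ref{lem:kernel}. The distance $t$ from $w$ to $\partial D_T$ is at most $\rho(w)$, so $q_{D_T}=\kappa(2t-t^2/R)^{-2}\ge q$. Near $\partial D_T$, the function $\psi_T$ vanishes and $\varphi_T$ is non-negative and subharmonic. Hence extension by zero preserves the inequalities.
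\end{proof}

\section{The inequality for plane triangles}\label{sec:tri}

In this section we prove Proposition~\ref{prop:tri}. We write $\bar A$ for the number of degrees in $A$ minus $60$, so that $\bar A_1+\bar A_2+\bar A_3=0$.

\subsection*{The holes}
For $0<A\le\pi/2$, let $H_A$ be the set of points of the triangle with vertices $0,e^{iA},e^{-iA}$ whose distance from both $e^{\pm iA}$ exceeds $r$. Each such point $\xi$ sees one of the radii $[0,e^{\pm iA}]$ under an angle of at least $\pi/2$. Hence $|\xi|^2<1-r^2=0.12$.

The function $X(t)=((1+t)/(1-t))^\gamma$ has positive Taylor coefficients, and $X(t)<1+2\gamma t+7t^2$ at $t=\sqrt{0.12}$. For fixed $|\xi|$, the function $P_\theta(\xi)^\gamma$ is convex in $\cos(\arg\xi-\theta)$. It follows that
\begin{equation}\label{eq:quad}
 P_\theta(\xi)^\gamma\le1+2\gamma\Real(\xi e^{-i\theta})+7|\xi|^2
 \qquad(|\xi|^2\le0.12).
\end{equation}
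Accordingly we put
\[
 b(A)=\int_{H_A}(1+7|\xi|^2)\,dA,\qquad
 y(A)=\frac{2\gamma}{\sin A}\int_{H_A}\Real\xi\,dA,\qquad N(A)=\ell(A)-b(A).
\]

\begin{lemma}\label{lem:hole}
\begin{enumerate}
\item[(i)] On $(0,A_0]$, the function $b$ is convex and $y<0.004$. Moreover, $y<0.0015$ for $A\le45\dg$, and $b+y\sin A\le0.0057\sin A$ for $A\le35\dg$.
\item[(ii)] For $A_0\le A\le\pi/2$, put $\delta=\pi/2-A$ and $a(\delta)=\sin\delta\cos\delta-0.88\,\delta$. Then
\begin{align}
 b&\le0.00195\bar A-0.0015, & b+y&\le0.00195\bar A+0.003,\label{eq:h1}\\
 b&\le0.0016\bar A+0.0009, & b+y&\le0.0016\bar A+0.0073,\label{eq:h2}\\
 b-0.42y&\le a(\delta)+0.0001, & b+y&\le a(\delta)+0.0096,\label{eq:h3}\\
 b+y&\le0.1345\,\delta, & b+y&\le0.0291.\label{eq:h4}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\alpha$ be the angle between $\xi$ and the nearer of $e^{\pm iA}$. In polar coordinates, $H_A$ is given by $|\xi|<s_0(\alpha)=\cos\alpha-\sqrt{\cos^2\alpha-0.12}$, and $s_0$ is increasing. Hence
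\[
 b(A)=\int_0^A\bigl(s_0^2+\tfrac72s_0^4\bigr)\,d\alpha,\qquad
 y(A)=\frac{40}{21}\int_0^1s_0\bigl(A-\arcsin(t\sin A)\bigr)^3\,dt .
\]
So $b$ is convex, $b/\sin A$ and $y$ are increasing, and $y\le\frac{40}{21}s_0(A)^3$. The assertions follow from $s_0(35\dg)<0.0769$, $s_0(45\dg)<0.0907$, $b(35\dg)<0.00276$, and the value $y(A_0)=0.0039\ldots$ given by the formula below.

(ii) Here $H_A$ is the triangle with two circular sectors of radius $r$ and angle $\delta$ removed. Its area is $a(\delta)$, and
\begin{align*}
 b&=\tfrac53\sin2\delta-\tfrac7{24}\sin4\delta-9.7504\,\delta+\tfrac{28}3r^3\sin\delta,\\
 y&=\tfrac{20}7\bigl(\tfrac23\sin^2\delta-r^2\delta\tan\delta+\tfrac23r^3(\sec\delta-1)\bigr).
\end{align*}
Since $\delta<0.354$, Taylor expansion gives
\begin{gather*}
 b\le0.1211\delta-0.395\delta^3-1.98\delta^5+0.91\delta^7,\\
 0.1766\delta^2-1.162\delta^4\le y\le0.1767\delta^2-1.145\delta^4,\\
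 a\ge0.12\delta-\tfrac23\delta^3+\tfrac2{15}\delta^5-0.0127\delta^7 .
\end{gather*}
Each of the eight inequalities thus becomes a polynomial inequality in $\delta$, which is checked by differentiation. We divide the first inequality in \eqref{eq:h4} by $\delta$. In reading order, the maxima then lie near $\delta=0.327$, $0.312$, $0.317$, $0.305$, $0.305$, $0.281$, $0.130$ and $0.265$.
\end{proof}

\subsection*{The ridges}
Write $\omega=\omega_1-\omega_2$, where $\omega_1(u)=(1/u-1/r^2)^+$, and correspondingly $\Lambda=\Lambda_1-\Lambda_2$. The function $\Lambda$ is increasing, and $\Lambda_2(\cos A)=0$ for $A\ge35\dg$.

Both $\Lambda_1$ and $\Lambda_2$ are convex. Indeed, each $\omega_i$ is convex and decreasing, and satisfies $\omega_i(u)\le u(1-u)|\omega_i'(u)|$. We may assume that $k^2\ge0.12$, and then $m'(k)/m(k)\ge-2/(1-k)-0.15$. Differentiating twice, and discarding the non-negative integral term, we get with $u=1-k^2$
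\begin{align*}
 \Lambda_i''(k)&\ge4k|\omega_i'(u)|\,m(k)+\omega_i(u)\,m'(k)\\
 &\ge k|\omega_i'(u)|\,m(k)\bigl(4-2k(1+k)-0.15k(1-k^2)\bigr)\ge0 .
\end{align*}

\begin{table}[ht]
\centering
\begin{tabular}{c|ccc|c|rr}
$[A',A'']$ & $k_*$ & $\Lambda_1(k_*)$ & $\Lambda_1'(k_*)$ & $b(A'')\le$ & $N'$ & $N''$\\ \hline
$[35\dg,40\dg]$ & 0.80 & 0.14276 & 0.7083 & 0.00333 & $0.0484$ & $0.0403$\\
$[40\dg,44\dg]$ & 0.74 & 0.10538 & 0.5490 & 0.00386 & $0.0406$ & $0.0334$\\
$[44\dg,49\dg]$ & 0.69 & 0.08040 & 0.4543 & 0.00465 & $0.0333$ & $0.0233$\\
$[49\dg,53\dg]$ & 0.63 & 0.05593 & 0.3645 & 0.00543 & $0.0235$ & $0.0153$\\
$[53\dg,57\dg]$ & 0.57 & 0.03637 & 0.2892 & 0.00643 & $0.0153$ & $0.0074$\\
$[57\dg,61\dg]$ & 0.52 & 0.02335 & 0.2325 & 0.00777 & $0.0074$ & $-0.0003$\\
$[61\dg,67\dg]$ & 0.45 & 0.00974 & 0.1565 & 0.01126 & $-0.0003$ & $-0.0111$\\
$[67\dg,A_0]$ & -- & -- & -- & 0.01497 & $-0.0113$ & $-0.0150$
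\end{tabular}
\medskip
\caption{Data for Lemma~\ref{lem:ell}(i).}\label{tab}
\end{table}

\begin{lemma}\label{lem:ell}
\begin{enumerate}
\item[(i)] On each interval $[A',A'']$ of Table~\ref{tab}, $N$ is at least the affine function of $A$ that takes the values $N'$ and $N''$ at the ends.
\item[(ii)] $\ell(A)\ge1.0057\sin A-0.88A+0.0097$ for $19\dg\le A\le35\dg$.
\item[(iii)] $\ell(A)\ge0.1452\sin A$ for $A\le19\dg$, and $\ell(A)\ge0.161A$ for $A\le12.5\dg$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Replace $\Lambda=\Lambda_1$ by its tangent at $k_*$, or by zero in the last row. The tangent is positive on the interval and has positive slope. So the resulting minorant of $\ell$ is concave in $A$, and so is $-b$. It is therefore enough to evaluate at the two ends, which gives the last two columns.

(ii) Divide by $0.572\sin A$. The right side becomes a convex function of $k=\cos A$: on this range the second derivative of $0.0097/\sin A$ with respect to $k$ exceeds $0.36$, while that of $0.88A/\sin A$ is below $0.31$. Its values at $35\dg$, $28\dg$ and $19\dg$ are less than $0.150$, $0.193$ and $0.244$.

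On $[28\dg,35\dg]$ and on $[19\dg,28\dg]$ we bound $\Lambda$ from below by a tangent of $\Lambda_1$ minus the chord of $\Lambda_2$. The tangents are taken at $0.85$ and $0.92$, and the data are
\begin{gather*}
 \Lambda_1(0.85)=0.1830\ldots,\quad \Lambda_1'(0.85)=0.919\ldots,\quad
 \Lambda_2(\cos28\dg)<0.0116,\\
 \Lambda_1(0.92)=0.2661\ldots,\quad \Lambda_1'(0.92)=1.57\ldots,\quad
 \Lambda_2(\cos19\dg)<0.0588 .
\end{gather*}
The first affine minorant exceeds $0.154$ at $35\dg$ and $0.201$ at $28\dg$. The second exceeds $0.195$ at $28\dg$ and $0.247$ at $19\dg$. This proves (ii).

(iii) Use the monotonicity of $\Lambda$, together with $\Lambda(\cos19\dg)>0.254$ and $\Lambda(\cos12.5\dg)>0.284$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tri}]
Let $n_i$ be the outer unit normal of the side opposite $A_i$, and put $y_i=y(A_i)$.

Suppose first that $A_3\le90\dg$. Then $H(T)$ is covered by rotated copies of the three sets $H_{A_i}$, with axes $n_i$. By \eqref{eq:quad},
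\begin{equation}\label{eq:I}
 I\le\sum_i b(A_i)+Y,\qquad Y=\Bigl|\sum_i y_i\sin A_i\;n_i\Bigr| .
\end{equation}
So it suffices to show that $\sum_iN(A_i)\ge Y$. We have $\sum_i\sin A_i\,n_i=0$. Since $Y$ is a convex function of $(y_1,y_2,y_3)$, inspection of the vertices of the cube $[0,\max y_i]^3$ gives $Y\le\max y_i$.

\emph{Case 1: $A_1\ge40\dg$.} Table~\ref{tab}, Lemma~\ref{lem:hole}(i) and \eqref{eq:h1} show that on $[40\dg,90\dg]$,
\[
 N\ge0.0015-0.00195\bar A,\qquad N-y\ge-0.003-0.00195\bar A .
\]
Apply the second inequality to an angle with the largest $y_i$, apply the first to the other two angles, and add.

\emph{Case 2: $35\dg\le A_1\le40\dg$.} The first row of the table gives $N(A_1)\ge0.0082-0.0016\bar A_1$. The other two angles lie in $[50\dg,90\dg]$. There the table and \eqref{eq:h2} give
\[
 N\ge-0.0009-0.0016\bar A,\qquad N-\max(y,0.004)\ge-0.0073-0.0016\bar A .
\]
Since $y_1<0.004$, adding three inequalities again gives $\sum_iN(A_i)\ge\max y_i$.

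\emph{Case 3: $19\dg\le A_1\le35\dg$.} Let $y'\ge y''$ be the numbers $y_2,y_3$. We have $|\sin A_2\,n_2+\sin A_3\,n_3|=\sin A_1<0.58$, so
\[
 Y\le y'-0.42y''+y_1\sin A_1 .
\]
Let $\hat a$ be the concave function that equals $a$ up to $17.5\dg$ and follows the tangent of $a$ from there on. The table shows that $-N(A)\le\hat a(\pi/2-A)$ for $55\dg\le A\le A_0$. Together with \eqref{eq:h3}, this gives on $[55\dg,90\dg]$
\[
 -N+y\le\hat a(\delta)+0.0096,\qquad -N-0.42y\le\hat a(\delta)+0.0001,
\]
where $\delta=\pi/2-A$. The values of $\delta$ for $A_2$ and $A_3$ add up to $A_1$. By concavity and Lemma~\ref{lem:hole}(i),
\begin{align*}
 I-\ell(A_2)-\ell(A_3)&\le0.0057\sin A_1+2a(A_1/2)+0.0097\\
 &=1.0057\sin A_1-0.88A_1+0.0097 .
\end{align*}
By Lemma~\ref{lem:ell}(ii), this is at most $\ell(A_1)$.

\emph{Case 4: $A_1\le19\dg$.} Now $A_2,A_3>A_0$. By \eqref{eq:I}, \eqref{eq:h4} and Lemma~\ref{lem:ell}(iii),
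\[
 I\le0.0057\sin A_1+0.1345A_1\le0.143\sin A_1\le\ell(A_1).
\]

It remains to treat $A_3>90\dg$. Then $A_1<45\dg$.

\emph{Case 5: $A_3>90\dg$ and $A_1\ge12.5\dg$.} Here $H(T)$ is covered by rotated copies of $H_{A_1}$ and $H_{A_2}$. We have $b+y\le0.0291$ for every angle, by \eqref{eq:h4} and Lemma~\ref{lem:hole}(i). So it suffices to show that
\[
 N(A)-y(A)\sin A\ge0.0291\qquad(12.5\dg\le A\le45\dg).
\]
We use Lemmas~\ref{lem:hole}(i) and~\ref{lem:ell}. Up to $19\dg$ the left side is at least $0.1395\sin12.5\dg>0.03$. On $[19\dg,35\dg]$ it is at least $\sin A-0.88A+0.0097>0.04$. On $[35\dg,45\dg]$ it is at least $0.0307-0.0015$.

\emph{Case 6: $A_3>90\dg$ and $A_1\le12.5\dg$.} Let $V_i$ be the vertex with angle $A_i$. We use polar coordinates at $V_1$. The triangle is swept by the chords from $V_1$ that make an angle $\vartheta\in[\vartheta_0-A_1,\vartheta_0]$ with the diameter. Here $\vartheta_0=\pi/2-A_2>A_1$ belongs to the chord $V_1V_3$. Put $\varepsilon=\vartheta_0-\vartheta$. If $\xi$ lies on the chord at distance $t$ from its far end, the law of cosines gives
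\[
 |\xi-V_3|^2=t^2+4\sin^2\varepsilon-4t\sin\varepsilon\sin\vartheta_0 .
\]

Suppose that $\xi\in H(T)$ and $t<r$. Since $\varepsilon\le\vartheta_0$, we get $t^2+4(1-t)\sin^2 12.5\dg>r^2$, and so $t>0.9311$. We also get $\sin\varepsilon>t\sin\vartheta_0$, which forces $\vartheta<0.017$. On a chord with $\vartheta<0.017$ we therefore have $r<|\xi-V_1|<1.0689$ and $|\xi|<0.071$ for all $\xi\in H(T)$. Its contribution to $I$, per unit angle, is at most
\[
 \tfrac12(1.0689^2-r^2)\,X(0.071)<0.161 .
\]

On every other chord, the points of $H(T)$ have distance at least $r$ from both ends. They satisfy $|\xi|\le\tau$, where $\tau^2=1+r^2-2r\cos\vartheta$. The contribution of such a chord is zero unless $\cos\vartheta>r$, and then it is at most
\[
 2\cos\vartheta\,(\cos\vartheta-r)\,X(\tau)\le\frac{(0.12-\tau^2)\,X(\tau)}{r}<0.161 .
\]
The middle expression has its maximum $0.1601\ldots$ near $\tau=0.145$. Hence $I\le0.161A_1\le\ell(A_1)$.
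\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:cover} there are finitely many active triangles $T$, and disjoint Borel sets $H_T\subset T\cap H$, that cover almost all of $H\cap\{|z|<\sigma_1\}$. Put $\Phi=\sum\varphi_T$ and $\Psi=\sum\psi_T$. Lemma~\ref{lem:wedge} gives $\sum\nu_T\le j(x)\mu$. So by Lemma~\ref{lem:phi}, $\Phi\ge0$ and
\begin{equation}\label{eq:sum}
 \Delta\Phi\ge q\Phi-j\mu,\qquad
 \Delta(\Phi-\Psi)\ge q\Phi-j\mu+4\sum\one_{H_T}.
\end{equation}

\emph{Step 1: $\Psi\le0.00344$.} For $w,\xi\in D_T$ we have $\sinh(d(w,\xi)/2)\ge|w-\xi|/R_0$. Hence only points $\xi\in H$ within distance $0.09$ of $w$ contribute to $\Psi(w)$. If there are any, then $\rho(w)>0.3$, and they all lie in the empty disc centred at $w$. Since the sets $H_T$ are disjoint and $J$ is decreasing,
\[
 \Psi(w)\le\frac2\pi\int_{\mathbb C}J\Bigl(2\operatorname{arsinh}\frac{|\zeta|}{R_0}\Bigr)dA(\zeta)
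 =R_0^2\int_0^{d_0}J(d)\sinh d\;dd<0.00344 .
\]

\emph{Step 2: $\Phi\le0.34$.} Put $W=0.028+\int_0^xj(t)\,dt/t$. Then
\[
 W\le0.268+\tfrac38\bigl(\log\tfrac53-0.32\bigr)<0.34 .
\]
By \eqref{eq:lap}, $\Delta W=xj'(x)/\rho^2-j\mu$. We claim that $xj'(x)\le\rho^2qW$, where $\rho^2q=\kappa/(2-rx)^2$. For $x>3/5$ the left side is at most zero. For $x<3/5$ the claim reads
\[
 0.4\,x\bigl((2-rx)^2-\kappa\bigr)\le0.028\,\kappa .
\]
Here the left side is less than $0.0677$ and the right side is greater than $0.0685$.

Thus $\Delta(\Phi-W)\ge q(\Phi-W)$ on $\D\setminus E$. The continuous function $\Phi-W$ is negative on $E$ and outside a compact set. By the maximum principle, $\Phi\le W$.

\emph{Step 3: the curvature inequality.} For $x\le1$ we have
\[
 rx(2-rx)\le x(2-x)\le\tfrac12\sqrt x\,(3-x),
\]
the last inequality being equivalent to $(\sqrt x-1)^2(2\sqrt x+3)\ge0$. For $x\ge1$ we have $rx(2-rx)\le1$. In both cases it follows that $q\ge\kappa R_0^{-2}e^{2U}>11.49\,e^{2U}$. By Step 2 and convexity,
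\[
 4(e^{2\Phi}-1)\le\frac{4(e^{0.68}-1)}{0.34}\,\Phi\le11.46\,\Phi .
\]
Put $v=U+\Phi-\Psi$. Adding \eqref{eq:U} and the second inequality in \eqref{eq:sum}, we obtain on $\{|z|<\sigma_1\}\setminus E$
\[
 \Delta v\ge4e^{2U}+q\Phi\ge4e^{2U+2\Phi}\ge4e^{2v}.
\]

\emph{Step 4: conclusion.} We finish as in Ahlfors' lemma \cite{Ahlfors,Heins}. In the coordinate $z$, the function $\tilde v=v+\log|F'|$ satisfies $\Delta_z\tilde v\ge4e^{2\tilde v}$ away from the critical points. Near a critical point $z_0$ of local degree $n\ge2$ it equals $(n/2-1)\log|z-z_0|+O(1)$. By Lemma~\ref{lem:E}(i) it is therefore bounded above on $|z|\le\sigma_1$. The positive part of
\[
 \tilde v-\log\frac{\sigma_1}{\sigma_1^2-|z|^2}
\]
is subharmonic and bounded off a finite set, and it vanishes near $|z|=\sigma_1$. Hence it vanishes identically. We may assume that $F'(0)\ne0$. Since $v\ge-0.00344$ by Step~1, we get $|F'(0)|\le e^{0.00344}/\sigma_1$. Now let $\sigma_1\to1$.
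\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F'(0)=1$ and $\beta(F)<\infty$. Proposition~\ref{prop:main}, applied to $R_0F/\beta(F)$, gives
\[
 \beta(F)\ge R_0e^{-0.00344}>0.460007 .\qedhere
\]
\end{proof}

\section{The numerical values}\label{sec:num}

Apart from $C$ and the series $G$, every number used above is a value of an elementary function. For $A\le A_0$, put $k=\cos A$, $h=\sin A$ and $t_0=\sqrt{k^2-0.12}$. The substitution $t=k-s$ gives
\[
 \Lambda_1(k)=\int_0^{t_0}m(k-t)\Bigl(\frac1{h^2+t^2}-\frac1{r^2}\Bigr)dt .
\]
Since $m$ is a quartic, this reduces to the integrals $I_n=\int_0^{t_0}t^n(h^2+t^2)^{-1}dt$. These are given by
\[
 I_0=\frac{\arccos(h/r)}{h},\qquad I_1=\log\frac rh,\qquad
 I_{n+2}=\frac{t_0^{\,n+1}}{n+1}-h^2I_n .
\]
The function $\Lambda_2$ involves in addition the integrals of $t^n(h^2+t^2)^{-1/2}$. The main term of $b$ is
\[
 \int_0^As_0^2\,d\alpha=h(k-t_0)-r^2\bigl(\pi/2-A-\arccos(h/r)\bigr).
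\]
The values were computed with six decimals, from closed forms or by quadrature, and not in interval arithmetic. The columns $\Lambda_1$ and $\Lambda_1'$ of Table~\ref{tab} are rounded to the digits shown, and the last three columns are rounded in the safe direction. For reference,
\begin{gather*}
 C\approx1.61598,\qquad \Lambda_1'(0.85)\approx0.9191,\qquad \Lambda_1'(0.92)\approx1.577,\\
 \Lambda_2(\cos28\dg)\approx0.01149,\qquad \Lambda_2(\cos19\dg)\approx0.05867,\\
 \Lambda(\cos19\dg)\approx0.2544,\qquad \Lambda(\cos12.5\dg)\approx0.2844 .
\end{gather*}

\section{What is not proved}\label{sec:limits}

We do not determine $B$. What is now known is $0.46<B<0.47187$, and after~\cite{Zhang} there is, to our knowledge, no conjectured value.

The remaining comments are heuristic. For the triangle with angles $54\dg,54\dg,72\dg$, the two sides of Proposition~\ref{prop:tri} differ by less than ten per cent. Raising $R_0$ by $0.001$ would use up this margin, so merely retuning the constants should gain very little. Larger losses occur in three places:
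\begin{enumerate}
\item[(1)] each potential is forced to vanish on the circumscribed circle;
\item[(2)] distances to the ridges are estimated through the circumcentre;
\item[(3)] the bound $\Phi\le0.34$, which determines $\gamma$, is probably far from the truth.
\end{enumerate}
A sharper treatment of these steps should raise the lower bound further. We see no way for an argument that treats one triangle at a time to reach the exact constant.

\end{document}
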